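# An Affine Invariant Conditional Gradient Framework with Applications to Packing, Covering and Semidefinite Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a randomized step-size rule accelerates the conditional gradient method on every compact convex set. In dimension $n$, our method converges at the rate $\tilde{\mathcal O}(n/k^2)$ for smooth objectives and $\tilde{\mathcal O}(n/k)$ for non-smooth objectives. It stores a constant number of vectors, spends $\mathcal O(n)$ operations per oracle call, and needs no smoothing, projection or proximal step. Both bounds are affine invariant up to logarithmic factors, and the factor $n$ is necessary. The same framework solves $d$ packing and covering constraints over an arbitrary compact convex set with $\tilde{\mathcal O}(d/\epsilon)$ linear minimizations. This improves the $\tilde{\mathcal O}(d/\epsilon^2)$ bound of the classical width-independent methods at the same cost per call.

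## 1 Introduction

Many problems in machine learning and combinatorial optimization fit the template
$$\min_{x\in\mathcal X}\ F(x):=f(x)+g(Ax),\tag{1.1}$$
where $\mathcal X\subset\mathbb R^n$ is convex and compact, $A\in\mathbb R^{d\times n}$, $f$ is convex and smooth, and $g$ is convex. Often the only affordable operation on $\mathcal X$ is the linear minimization oracle
$$\mathrm{lmo}_{\mathcal X}(v)\in\arg\min_{x\in\mathcal X}\langle v,x\rangle ,$$
such as an eigenvector or a shortest path computation. The conditional gradient method (CGM) is designed for this setting. Between oracle calls, it only updates a few vectors.

The price is slow convergence. Without further assumptions on $\mathcal X$, the known rate is $\mathcal O(1/k)$ for smooth problems. Yurtsever et al. (2018) reach $\mathcal O(1/\sqrt k)$ for (1.1), including affine constraints, by smoothing $g$. Smoothing destroys the affine invariance of CGM, and they leave its recovery open.

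These rates are optimal while $k$ is smaller than the dimension (Jaggi, 2013; Lan, 2014). Beyond that point, cutting plane methods need far fewer calls, but they store and update an $n\times n$ matrix.

In this paper, we improve the rates and keep the cheap iterations. We alternate between adding an atom to a primal sum and adding a subgradient to a dual sum. Each weight comes from a line search that passes the minimum and continues until the function has risen by an exponential random variable. We prove that the unnormalized duality gap then stays at $\tilde{\mathcal O}(n)$, while the total weight grows.

Our contributions are as follows:

▷ We prove the affine invariant rate $\tilde{\mathcal O}(nC_f/k^2+nC_g/k)$ for (1.1) with finite $g$. Here $C_f$ is the curvature constant of $f$, and $C_g$ is its analogue for the non-smooth term. The method needs neither constant.

▷ We solve mixed packing and covering problems with $\tilde{\mathcal O}(d/\epsilon)$ lmo calls and $\mathcal O(d)$ operations per call. The width enters only through logarithms.

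▷ We show that these guarantees tolerate polynomially small oracle errors.

▷ We apply the framework to bilinear games with two best-response oracles, to affine constraints, and to semidefinite programs.

**Roadmap.** Section 2 fixes the setting. Section 3 presents the framework and its guarantees, and Section 4 implements the line search with inexact oracles. Section 5 discusses applications and earlier work, and Section 6 concludes. The proofs are in the appendix.

## 2 Notation & Preliminaries

We write $\|\cdot\|$ for the Euclidean norm, $t_\pm=\max\{\pm t,0\}$, and $W'(Z;w)$ for the one-sided derivative of a convex function $W$ at $Z$ along $w$. The symbol $c_0$ denotes a sufficiently large absolute constant, and $\tilde{\mathcal O}$ hides logarithmic factors. We count real arithmetic operations, including $\exp$, $\log$ and random draws.

**Domain.** Let $\mathcal X^+$ be a compact convex set containing all points within distance $r>0$ of $\mathcal X$. After a translation and a scaling, $\mathcal X^+$ lies in the unit ball. We assume that $F$ is finite and convex near $\mathcal X^+$, and that its subgradients on $\mathcal X^+$ have norm at most $G$. The numbers $r$ and $G$ affect our bounds only through logarithms. Indicator functions are treated in Section 5.3.

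**Oracles.** Besides $\mathrm{lmo}_{\mathcal X}$, we use a first-order oracle that returns the value and an arbitrary subgradient of $F$ at points of $\mathcal X^+$. The optimal value is $F^\star$.

**Curvature.** We call $C_f,C_g\ge0$ *curvature constants* of $F$ if
$$F(y+\gamma(s-y))-F(y)-\gamma F'(y;s-y)\le C_f\gamma^2+C_g\gamma\tag{2.1}$$
for all $y\in\mathcal X^+$, $s\in\mathcal X$ and $\gamma\in[0,1]$. This definition is affine invariant. If $f$ is $L_f$-smooth and $g$ is $L_g$-Lipschitz with respect to *any* norms, we can take
$$C_f=\tfrac12L_f\operatorname{diam}(\mathcal X^+)^2,\qquad C_g=2L_g\operatorname{diam}(A\mathcal X^+),$$
with diameters measured in those norms. The pair $(0,4G)$ is always valid.

**Packing & covering.** Suppose that $0\le (Ax)_i\le\rho$ for all $x\in\mathcal X$ and all $i$, where $\rho\ge1$ is the *width*. Given signs $\tau_i\in\{+1,-1\}$, the mixed packing and covering problem is to
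$$\text{find }x\in\mathcal X\quad\text{such that}\quad\tau_i\big((Ax)_i-1\big)\le0,\qquad i=1,\dots,d.\tag{2.2}$$
Rows with $\tau_i=1$ are packing rows, and the others are covering rows. An *$\epsilon$-solution* is a point of $\mathcal X$ that satisfies (2.2) with right-hand side $\epsilon$. We assume $d\ge2$.

## 3 Algorithm & Convergence

Our framework acts on two convex functions $U,V:\mathbb R^N\to\mathbb R$, with $N\ge2$. In the applications, their sum
$$H(X,P)=U(X)+V(P)$$
is an unnormalized duality gap. Fix an integer $Q\ge c_0N$ such that $U$ and $V$ are $Q$-Lipschitz, and put
$$\mathcal L=\log Q,\qquad\sigma=Q^{-5},\qquad E=25N\mathcal L .$$

### 3.1 The Step-Size Rule

The *rise* of a convex function $q$ on $[0,Q]$ is
$$R(\lambda)=q(\lambda)-\min_{0\le t\le\lambda}q(t)=\int_0^\lambda q'(t)_+\,dt .$$

> **Move$(W,Z,w)$**
>
> 1. Draw a *jitter* $\zeta$ uniformly from $[-\sigma/2,\sigma/2]^N$, and a *threshold* $\xi\sim\mathrm{Exp}(1)$.
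> 2. Let $R$ be the rise of $q(\lambda)=W(Z+\zeta+\lambda w)$.
> 3. Take the largest $\lambda\in[0,Q]$ with $R(\lambda)\le\xi$, and return $(Z+\zeta+\lambda w,\ \lambda)$.

We call the move *capped* if $\lambda=Q$. The description above is the *ideal* move. Our algorithms and theorems use its implementation by bisection, given in Section 4, which makes $\mathcal O(\mathcal L)$ oracle calls.

> **Algorithm 1: CGM with random overshoot**
>
> **Input:** $X_0,P_0\in\mathbb R^N$ of norm at most $Q$.
>
> Set $X=X_0$ and $P=P_0+\zeta$, where $\zeta$ is a jitter.
>
> **for** $k=1,\dots,Q$ **do**
>
> - *Primal move:* take $S_k\in-\partial V(P)$ and set $(X,\lambda_k)=\mathrm{Move}(U,X,S_k)$.
> - *Dual move:* take $p_k\in\partial U(X)$ and set $(P,\mu_k)=\mathrm{Move}(V,P,p_k)$.
>
> The run ends after the first capped move, or when a stopping test supplied by the application succeeds.

Where $U$ and $V$ are differentiable, the slopes of $H$ along the primal and dual directions are opposite numbers. Each move ends with a positive slope, so the next one starts downhill. A move may still increase $H$ by about $\xi$. Our main technical result says that these increases do not accumulate.

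**Theorem 3.1.** *With probability at least $1-1/Q$, Algorithm 1 satisfies the following:*

*(i) $H(X,P)\le H(X_0,P_0)+E$ after every move.*

*(ii) $U'(X;S_k)\le Q^{-2}$ at the start of every primal move with $k\ge2$.*

### 3.2 Composite Problems

Given an accuracy $\epsilon\in(0,G]$ and a failure probability $\alpha\in(0,1)$, set $N=n+1$ and $Q=\lceil c_0(nG/(r\epsilon\alpha))^2\rceil$.

We maintain a point $\hat x\in\mathcal X$ and bounds $\underline F\le F^\star\le F(\hat x)\le\overline F$. Initially $\hat x$ is arbitrary and $[\underline F,\overline F]=[\hat F-2G,\hat F+G]$, where $\hat F$ is the value reported at $\hat x$.

A stage has gap $\Delta=\overline F-\underline F>\epsilon$ and level $\ell=(\underline F+\overline F)/2$. Let
$$\mathcal P=\big\{p\in\mathbb R^N:\ \|p\|\le Q,\ \ \langle p,(y,1)\rangle\le (F(y)-\ell)/\Delta\ \ \forall y\in\mathcal X^+\big\},$$
and define
$$U(X)=\max_{p\in\mathcal P}\langle p,X\rangle,\qquad V(P)=-\min_{s\in\mathcal X}\langle P,(s,1)\rangle .\tag{3.1}$$
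One lmo call evaluates $V$ and gives a direction $S_k=(s_k,1)$ with $s_k\in\mathcal X$.

For $y\in\mathcal X^+$ and $v\in\partial F(y)$, the vector $(v,F(y)-\langle v,y\rangle-\ell)/\Delta$ has norm at most $8G/\epsilon$ and belongs to $\mathcal P$. Hence it is a subgradient of $U$ at $t(y,1)$ for every $t>0$, and
$$U\big(t(y,1)\big)=t\,(F(y)-\ell)/\Delta .\tag{3.2}$$
The algorithm evaluates $U$ only at points of this form.

> **Algorithm 2: Composite problems**
>
> **while** $\overline F-\underline F>\epsilon$ **do**
>
> Set $x=\hat x$, $\Lambda=1$, $T=0$. Run Algorithm 1 on (3.1) from $X_0=(\hat x,1)$ and $P_0=0$, with these updates and tests:
>
> - After a primal move, set $\Lambda\leftarrow\Lambda+\lambda_k$ and $x\leftarrow x+\frac{\lambda_k}{\Lambda}(s_k-x)$. If $U(X)+1\le\Lambda/4$, set $\hat x=x$ and $\overline F=\ell+\Delta/4$, and end the stage.
> - After a dual move, set $T\leftarrow T+\mu_k$. If $V(P)+1\le T/4$, set $\underline F=\ell-\Delta/4$ and end the stage.
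>
> **return** $\hat x$

**Theorem 3.2.** *Let $C_f,C_g$ be any curvature constants of $F$. With probability at least $1-\alpha$, Algorithm 2 returns $\hat x\in\mathcal X$ with $F(\hat x)-F^\star\le\epsilon$ after*
$$\mathcal O\left(\sqrt{\frac{n\mathcal L\,C_f}{\epsilon}}+\frac{n\mathcal L\,C_g}{\epsilon}+\mathcal L^2\right)$$
*iterations in total. If $C_g=0$, the number of iterations is also $\mathcal O(C_f/\epsilon+\mathcal L^2)$. Each iteration makes $\mathcal O(\mathcal L)$ oracle calls, with $\mathcal O(n)$ further operations per call. The algorithm stores $\mathcal O(1)$ vectors.*

**Remark.** An invertible affine change of variables does not affect the atoms, the linearizations or the rise. Only the jitter refers to a coordinate system, and the coordinates enter the bound only through $\mathcal L$.

If $F$ depends on $x$ only through $Mx\in\mathbb R^m$, we can run the algorithm on $M\mathcal X$ and replace $n$ by $m$. In particular, $m=d+1$ when $f$ is linear.

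### 3.3 Packing & Covering

For (2.2) with $\epsilon\in(0,1]$, set $N=d$ and $Q=\lceil c_0(d\rho/(\epsilon\alpha))^2\rceil$. Define $z_i(x)=\tau_i((Ax)_i-1)-\epsilon/2$ and
$$U(X)=d\log\sum_{i=1}^d e^{X_i/d},\qquad V(P)=-\min_{s\in\mathcal X}\langle P,z(s)\rangle .\tag{3.3}$$
One lmo call evaluates $V$ and gives $S_k=z(s_k)$.

> **Algorithm 3: Packing and covering**
>
> Set $\Lambda=T=0$ and take any $x\in\mathcal X$. Run Algorithm 1 on (3.3) from $X_0=0$ and $P_0=Q^{-4}\mathbf 1$. Update $\Lambda$, $x$ and $T$ as in Algorithm 2.
>
> - After a primal move, return $x$ if $U(X)+1\le\epsilon\Lambda/2$.
> - After a dual move, return "infeasible" if $V(P)+1\le\epsilon T/2$.

The choice of $P_0$ keeps all prices $P_i$ nonnegative.

**Theorem 3.3.** *With probability at least $1-\alpha$, Algorithm 3 stops after $\mathcal O(d\mathcal L/\epsilon)$ iterations. It either returns an $\epsilon$-solution of (2.2) or correctly reports that (2.2) is infeasible. Thus it makes*
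$$\mathcal O\left(\frac d\epsilon\log^2\frac{2d\rho}{\epsilon\alpha}\right)$$
*lmo calls. Apart from products with $A$ and $A^\top$ and the update of $x$, it uses $\mathcal O(d)$ storage and $\mathcal O(d)$ operations per call.*

## 4 Convergence with Inexact Oracles

Fix $\delta=Q^{-42}$. We have not optimized this exponent. An *inexact oracle* for $W$ returns, at a point $Z$, a number $\hat W$ and a vector $v$ with $\|v\|\le Q$ such that
$$\hat W\ge W(Z)-\delta\qquad\text{and}\qquad W(Z')\ge\hat W+\langle v,Z'-Z\rangle\quad\forall Z'.\tag{4.1}$$
In particular, $\hat W\le W(Z)$ and $v$ is a $\delta$-subgradient. The errors may depend arbitrarily on the past. Exact oracles are a special case.

We implement step 3 of Move as follows.

1. Bisect $[0,Q]$ on the sign of the reported slope $\langle v,w\rangle$ until the interval has length at most $\delta/Q^2$. Let $\lambda_0$ be its left endpoint.
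2. Put $\hat R(\lambda)=0$ for $\lambda\le\lambda_0$, and $\hat R(\lambda)=\hat q(\lambda)-\hat q(\lambda_0)$ otherwise. Here $\hat q$ denotes reported values.
3. If $\hat R(Q)\le\xi$, take $\lambda=Q$. Otherwise, find by bisection an integer $j$ with $\hat R(j\sigma)\le\xi<\hat R((j+1)\sigma)$, and draw $\lambda$ uniformly from $[j\sigma,(j+1)\sigma)$.

This takes $\mathcal O(\mathcal L)$ oracle calls.

**Theorem 4.1.** *Theorems 3.1, 3.2 and 3.3 remain valid when all values and subgradients of $U$ and $V$ come from oracles satisfying (4.1).*

For $V$, condition (4.1) holds if the lmo returns a point of $\mathcal X$ with additive error at most $\delta$. For $U$ in (3.1), it suffices to return an affine minorant of $F$ on $\mathcal X^+$ whose slope has norm at most $G$ and whose error at the query is at most $\delta\epsilon/(2Q^2)$. Indeed, $t\le 2Q^2$ in (3.2) at every query.

## 5 Applications & Related Work

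Cutting plane methods need only $\tilde{\mathcal O}(n)$ oracle calls, but they use order $n^2$ storage and work per call (Vaidya, 1996; Jiang et al., 2020). We do not improve their call count. Below, we compare with methods whose overhead per call is linear.

### 5.1 Smooth Problems

Classical CGM needs $\mathcal O(C_f/\epsilon)$ calls (Frank & Wolfe, 1956; Jaggi, 2013). Faster rates are known under further assumptions, for example:

- on polytopes (Lacoste-Julien & Jaggi, 2015);
- on strongly convex sets (Garber & Hazan, 2015; see also arXiv:2612.16902);
- under other conditions on the domain (Pokutta, 2026).

Theorem 3.2 gives $\tilde{\mathcal O}(\min\{C_f/\epsilon,\sqrt{nC_f/\epsilon}\})$ on every compact convex set, including the spectrahedron. It assumes no strong convexity, error bound or strict complementarity.

### 5.2 Non-Smooth & Minimax Problems

CGM with subgradients in place of gradients can fail to converge (Nesterov, 2018). Known remedies use smoothing (Lan, 2014; Yurtsever et al., 2018) or auxiliary Euclidean steps (Thekumparampil et al., 2020; Asgari & Neely, 2023). They need $\mathcal O(1/\epsilon^2)$ calls, with constants tied to a chosen norm. Theorem 3.2 gives $\tilde{\mathcal O}(nC_g/\epsilon)$ in all norms at once. Up to logarithms, this restores the affine invariance sought by Yurtsever et al. (2018).

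For $F(x)=\max_{y\in\mathcal Y}\langle Ax,y\rangle$, a subgradient costs one call to $\mathrm{lmo}_{\mathcal Y}$. Algorithm 2 is then a form of fictitious play with random weights and restarts, and it converges at the rate $\tilde{\mathcal O}(n/k)$. In contrast, fictitious play with uniform weights can be as slow as $k^{-1/n}$ under adversarial tie-breaking (Daskalakis & Pan, 2014).

### 5.3 Problems with Affine Constraints

Let $g$ be the indicator of a closed convex set $\mathcal K$. Suppose that strong duality holds with a dual solution $y^\star$. Measure distances to $\mathcal K$ in any norm, and let $\varrho>0$ bound the dual norm of $y^\star$. Then
$$f(x)-f^\star\ge-\varrho\operatorname{dist}(Ax,\mathcal K)\qquad\forall x\in\mathcal X.\tag{5.1}$$
Apply Theorem 3.2 to $f(x)+2\varrho\operatorname{dist}(Ax,\mathcal K)$, whose minimum is $f^\star$. By (5.1), the output satisfies $f(x)-f^\star\le\epsilon$ and $\operatorname{dist}(Ax,\mathcal K)\le\epsilon/\varrho$.

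For a linear objective, both the objective residual and the feasibility gap therefore decay as $\tilde{\mathcal O}(d/k)$. This covers semidefinite programs with bounded trace and $d$ constraints. Yurtsever et al. (2019) observe rates of $1/k$ or better in experiments with their augmented Lagrangian variant of CGM, for which they prove $\mathcal O(1/\sqrt k)$.

### 5.4 Packing, Covering & Semidefinite Programming

Lagrangian relaxation methods for (2.2) are essentially CGM applied to an exponential or logarithmic potential (Plotkin et al., 1995). Their width-independent versions take $\tilde{\mathcal O}(d/\epsilon^2)$ steps (Grigoriadis & Khachiyan, 1996; Young, 2001; Garg & Könemann, 2007).

A $1/\epsilon$ dependence is known when the oracle solves quadratic programs (Bienstock & Iyengar, 2006), and for explicitly listed packing problems (Allen-Zhu & Orecchia, 2015). To our knowledge, Theorem 3.3 is the first such bound with only an lmo and linear overhead. It is consistent with the $1/\epsilon^2$ lower bound of Klein & Young (2015), which concerns fewer than $d$ calls.

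As an example, let $\mathcal X$ be a spectrahedron and let the constraint matrices be positive semidefinite, as in max-cut and phase retrieval. An equality with a positive right-hand side is a pair of rows in (2.2). A positive semidefinite objective is one more row, whose target value can be found by bisection. Then $\tilde{\mathcal O}(d/\epsilon)$ extreme eigenvector computations give relative error $\epsilon$ in *every* row. The trace bound appears only inside the logarithms.

### 5.5 Dependence on the Dimension

The simplex example of Jaggi (2013) and Lan (2014) shows that the dimension factors are necessary. Consider any method that outputs a convex combination of its starting point and its lmo answers. Let $\mathcal X$ be the simplex in $\mathbb R^n$ with $n$ even, let $\mathcal X^+$ be a thin neighborhood, and start at a vertex.

After $k=n/2-1$ calls that return vertices, the output has at most $n/2$ nonzero entries. Hence
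$$\|x-\mathbf 1/n\|^2\ge1/n\qquad\text{and}\qquad\|x-\mathbf 1/n\|_1\ge1 .$$
These two objectives have minimum zero and curvature constants $(3,0)$ and $(0,5)$. A guarantee $c(n)C_f/k^2$ or $c(n)C_g/k$ thus requires $c(n)=\Omega(n)$.

Likewise, every $\epsilon$-solution of the packing problem $dx\le\mathbf 1$ on the simplex in $\mathbb R^d$ uses at least $d/2$ vertices.

### 5.6 Origins of the Technique

Averaging both atoms and gradients appears in Lan (2014), and our stages follow the level method of Lemaréchal et al. (1995). In continuous time, fictitious play conserves the unnormalized gap (Harris, 1998) and has a Hamiltonian structure (Ostrovski & van Strien, 2011).

Moving until the energy rises by an exponential variable is the event rule of rejection-free Monte Carlo (Peters & de With, 2012; Bouchard-Côté et al., 2018). Lemma A.2 is a version of the balance property behind that rule, and Lemma A.3 adapts an idea of Lee et al. (2018).

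Our contribution is to use this rule to discretize best-response dynamics, and to bound the gap by a volume argument. No mixing time is needed.

## 6 Conclusions

A line search with a random overshoot gives CGM the rates $\tilde{\mathcal O}(n/k^2)$ and $\tilde{\mathcal O}(n/k)$ on arbitrary compact convex sets. It also removes a factor $1/\epsilon$, up to logarithms, from Lagrangian relaxation for packing and covering.

The results are theoretical, and we report no experiments. Our analysis needs much more accurate oracles than classical CGM does, so fewer eigenvector computations need not mean fewer matrix-vector products. We leave multiplicative oracle errors and deterministic step-size rules for future work. We do not claim that the exponents of $k$ are optimal.

# Appendix

We work with inexact oracles throughout, so the proofs below also establish Theorem 4.1.

## A1 Preliminaries

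In this section, $W:\mathbb R^N\to\mathbb R$ is convex and $Q$-Lipschitz, and all directions have norm at most $Q$. Restrictions of $W$ to rays, and their rises, are therefore $Q^2$-Lipschitz. If two functions differ by at most $t$ on $[0,Q]$, their rises differ by at most $2t$.

Let $\varphi$ be the density of the jitter, and put $\eta=Q^{-3}$. One jitter changes $W$ by at most $\eta$. A sum of at most $Q+1$ jitters has entries of size at most $Q^{-4}$, and hence norm at most $Q^{-3}/2$.

**Lemma A.1.** *An implemented move satisfies $|\hat R-R|\le3\delta$. Its output $(Z',\lambda)$ satisfies $W(Z')\le W(Z)+\xi+1$. If it is not capped, the rise $R^0$ of $t\mapsto W(Z+tw)$ satisfies $|R^0(\lambda)-\xi|\le1/2$.*

*Proof.* Let $[\lambda_0,\lambda_1]$ be the final interval of the first bisection. By (4.1) and the signs of the reported slopes, $q\ge q(\lambda_0)-\delta$ on $[0,\lambda_0]$ and $q\ge q(\lambda_1)-\delta$ on $[\lambda_1,Q]$. Between these points, $q$ varies by at most $\delta$. Hence $q(\lambda_0)\le\min_{[0,Q]}q+2\delta$.

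It follows that $0\le R\le2\delta$ on $[0,\lambda_0]$. For $\lambda>\lambda_0$, the rise $R(\lambda)$ is within $2\delta$ of $q(\lambda)-q(\lambda_0)$. Using reported values adds an error of at most $\delta$, which proves the first claim.

Consequently $R(\lambda)\le\xi+3\delta+Q^2\sigma$, and $R(\lambda)\ge\xi-3\delta-Q^2\sigma$ if the move is not capped. The remaining claims follow from $|R-R^0|\le2\eta$ and $W(Z')\le W(Z)+\eta+R(\lambda)$. ∎

The next lemma is the core of the analysis. Define
$$\pi_\pm(Z)=W'(Z;w)_\pm\,e^{-W(Z)} .$$

**Lemma A.2.** *Fix $w$. On the event that it is not capped, the endpoint of an ideal move from $Z$ has a density $\kappa(Z,Z')$ satisfying*
$$\kappa(Z,Z')\le e^{\eta}Q\sigma^{-N}e^{W(Z)}\,\pi_+(Z'),\tag{A.1}$$
$$\int\pi_-(Z)\,\kappa(Z,Z')\,dZ\le e^{\eta}\,\pi_+(Z').\tag{A.2}$$

*Proof.* Given $\zeta$, the step is at least $\lambda$ with probability $e^{-R(\lambda)}$. So it has density $q'(\lambda)_+e^{-R(\lambda)}$ on $[0,Q)$.

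Let $m(Z)=\inf_{t\ge0}W(Z+tw)$, with the convention $e^{-\infty}=0$. Where $q'(\lambda)>0$, the endpoint $Z'=Z+\zeta+\lambda w$ satisfies $R(\lambda)=W(Z')-m(Z+\zeta)$. Since $m(Z+\zeta)\le m(Z)+\eta$, we obtain
$$\kappa(Z,Z')\le e^{\eta}\,\pi_+(Z')\,e^{m(Z)}\int_0^Q\varphi(Z'-Z-\lambda w)\,d\lambda .$$
The bounds $m\le W$ and $\varphi\le\sigma^{-N}$ give (A.1).

For (A.2), multiply by $\pi_-(Z)$, integrate, and substitute $Z=Z'-\zeta-\lambda w$. It suffices to show, for each $\zeta$, that
$$\int_0^Q(\pi_-e^{m})(Z'-\zeta-\lambda w)\,d\lambda\le1 .$$
Let $\psi(t)=W(Z'-\zeta+tw)$ and $\psi_\ast=\inf_{\mathbb R}\psi$. By convexity, $\{\psi'<0\}$ is an interval, and $m=\psi_\ast$ at the corresponding points. The integral is thus at most
$$\int_{\{\psi'<0\}}-\psi'(t)\,e^{\psi_\ast-\psi(t)}\,dt .$$
The integrand is the derivative of $e^{\psi_\ast-\psi(t)}$, which takes values in $[0,1]$. So the integral is at most $1$. ∎

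**Lemma A.3.** *Let $Z'$ be the endpoint of an ideal move from a fixed point $Z$. With probability at least $1-Q^{-3}$, either the move is capped or any two $\delta$-subgradients of $W$ at $Z'$ are within distance $Q^{-13}$. The same bound holds for $Z'=Z+\zeta$.*

*Proof.* Let $h=Q^{-27}$, let $e_i$ be the coordinate vectors, and put
$$D(Y)=\frac1h\sum_{i=1}^N\big(W(Y+he_i)+W(Y-he_i)-2W(Y)\big).$$
Every $\delta$-subgradient $v$ at $Y$ satisfies
$$W(Y)-W(Y-he_i)-\delta\le hv_i\le W(Y+he_i)-W(Y)+\delta .$$
Hence two of them are within distance $D(Y)+2N\delta/h\le D(Y)+Q^{-14}$.

For a convex $Q$-Lipschitz function $\psi$ on $\mathbb R$, the second difference $\psi(t+h)+\psi(t-h)-2\psi(t)$ is nonnegative. Its integral over $\mathbb R$ is $h^2(\psi'(+\infty)-\psi'(-\infty))\le2Qh^2$. Therefore, for every fixed $Y$,
$$\mathbb E\,D(Y+\zeta)\le2NQh/\sigma\le Q^7h .$$
On $\{\lambda<Q\}$, the pair $(\zeta,\lambda)$ has density at most $Q^2\varphi(\zeta)$. Integrating over $\lambda$ gives $\mathbb E[D(Z');\lambda<Q]\le Q^{10}h=Q^{-17}$. Markov's inequality at level $Q^{-14}$ proves both claims. ∎

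**Lemma A.4.** *Suppose that $\|\hat w-w\|\le Q^{-13}$. The implemented move from $Z$ along $\hat w$ can be coupled with the ideal move from $Z$ along $w$ so that, with probability at least $1-5Q^{-3}$, either both are capped or they return the same output.*

*Proof.* Let $R_\zeta$ be the rise on the ideal ray. Let $\omega_\zeta=R_\zeta'e^{-R_\zeta}$ be the density of the ideal step on $[0,Q)$. Let $\bar\omega_\zeta$ be obtained by averaging $\omega_\zeta$ over each cell $[j\sigma,(j+1)\sigma)$.

*Finding the cell.* Use the same $\zeta$ and $\xi$ in both moves. The two rays stay within distance $Q^{-12}$, so Lemma A.1 gives $|\hat R-R_\zeta|\le3Q^{-11}$. Every comparison with $\xi$ is then answered as it would be for $R_\zeta$, unless $\xi$ lies within $3Q^{-11}$ of one of the $Q^6+1$ values $R_\zeta(j\sigma)$. This exception has probability at most $Q^{-3}$.

Up to this error in total variation, the two moves are capped with the same probability, and otherwise the implemented pair $(\zeta,\lambda)$ has density $\varphi(\zeta)\bar\omega_\zeta(\lambda)$.

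*Correcting the direction.* The implemented endpoint is $Z+\zeta'+\lambda w$, where $\zeta'=\zeta+b$ and $b=\lambda(\hat w-w)$ has norm at most $Q^{-12}$. The pair $(\zeta',\lambda)$ has density $\varphi(\zeta'-b)\bar\omega_{\zeta'-b}(\lambda)$. On the $j$th cell,
$$\bar\omega_\zeta=\sigma^{-1}\big(e^{-R_\zeta(j\sigma)}-e^{-R_\zeta((j+1)\sigma)}\big).$$
This is at most $Q^2$ and is $4Q^6$-Lipschitz in $\zeta$. Also $\|\varphi(\cdot-b)-\varphi\|_{L^1}\le2\|b\|_1/\sigma\le Q^6\|b\|$. So the density of $(\zeta',\lambda)$ is within $L^1$ distance
$$Q\,(Q^8+4Q^6)\,Q^{-12}\le2Q^{-3}$$
of $\varphi(\zeta')\bar\omega_{\zeta'}(\lambda)$.

*Removing the grid.* The density $\omega_\zeta$ is the product of a monotone function with values in $[0,Q^2]$ and a monotone function with values in $[0,1]$. Its total variation is at most $2Q^2$. Hence $\|\omega_\zeta-\bar\omega_\zeta\|_{L^1}\le2Q^2\sigma=2Q^{-3}$.

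Add the three errors, treat all capped outcomes as a single outcome, and take a maximal coupling. ∎

## A2 Convergence analysis

### Proof of Theorem 3.1

Consider first the *ideal chain*. It runs Algorithm 1 with exact gradients and ideal moves, has no stopping tests, and is killed at a capped move. All densities below refer to the event that the chain is alive. Put
$$u(X,P)=-\langle\nabla U(X),\nabla V(P)\rangle,\qquad H_0=H(X_0,P_0).$$
The function $u$ is defined almost everywhere. The slope of $U$ along the primal direction is $u$, and the slope of $V$ along the dual direction is $-u$.

The point $P_0+\zeta$ has density at most $\sigma^{-N}e^{\eta+V(P_0)-V(P)}$. By (A.1), the density of $(X,P)$ after the first move is at most
$$e^{2\eta}Q\sigma^{-2N}\,u_+\,e^{H_0-H}.$$

In a dual move, $X$ and the direction $\nabla U(X)$ are fixed. Applying (A.2) for each $X$ turns a density bound $Mu_+e^{-H}$ into $e^\eta Mu_-e^{-H}$. In the same way, a primal move turns $Mu_-e^{-H}$ into $e^\eta Mu_+e^{-H}$. There are at most $2Q$ moves. By induction, the density after each move is at most
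$$2Q^{10N+1}\,u_\pm\,e^{H_0-H},\tag{A.3}$$
with $u_+$ after primal moves and $u_-$ after dual moves. In particular, all required gradients exist almost surely, and $u<0$ almost surely after each dual move.

The state stays in the cube $[-2Q^3,2Q^3]^{2N}$, and $|u|\le Q^2$. Integrating (A.3), we find that after any given move
$$\Pr\big[\text{alive and }H>H_0+20N\mathcal L\big]\le2Q^{10N+3}(4Q^3)^{2N}Q^{-20N}\le Q^{-3}.$$
The last step uses $N\ge2$ and $Q\ge c_0$.

Now couple the actual algorithm with the ideal chain, one move at a time. Suppose that their states agree and that the conclusion of Lemma A.3 has held so far. The reported direction is then within $Q^{-13}$ of the ideal direction. So Lemma A.4 applies conditionally on the past, and the ideal chain keeps its law.

Take a union bound over at most $2Q$ moves. Outside an event of probability $\mathcal O(Q^{-2})\le1/Q$, all of the following hold:

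- The states agree after every uncapped move of the algorithm.
- Every reported direction is within $Q^{-13}$ of the ideal one.
- After every uncapped move, $H\le H_0+20N\mathcal L$.
- Every threshold drawn by the algorithm is at most $3\mathcal L$.

By Lemma A.1, a final capped move adds at most $3\mathcal L+1$ to $H$. This proves (i).

At the start of a primal move with $k\ge2$, the function $U$ is differentiable at $X$ and $u<0$. Hence $U'(X;S_k)\le u+Q\cdot Q^{-13}\le Q^{-2}$, which proves (ii). ∎

### A progress inequality

By Chernoff and union bounds, the thresholds in a run have the following properties with probability at least $1-1/Q$:

- **(T1)** All of them are at most $3\mathcal L$.
- **(T2)** For every $k\le Q$, at least $k/4-\mathcal O(\mathcal L)$ of the first $k$ primal thresholds are at least $1$.
- **(T3)** For every $k\le Q$, the thresholds of the first $k$ iterations sum to $\mathcal O(k+\mathcal L)$.

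From now on, we assume these properties and the conclusions of Theorem 3.1.

Call an iteration *unsuccessful* if both of its stopping tests fail. In both applications we will see that a capped move passes its test, so unsuccessful iterations contain no capped move. Call an unsuccessful iteration *regular* if $k\ge2$ and its primal threshold is at least $1$. By (T2), if there are $J$ regular iterations, there are $\mathcal O(J+\mathcal L)$ unsuccessful ones.

For a primal move from $X$, write $q_k(t)=U(X+tS_k)$. In a regular iteration, Lemma A.1 and convexity give
$$\tfrac12\le\int_0^{\lambda_k}q_k'(t)_+\,dt\le\int_0^{\lambda_k}\big(q_k'(t)-q_k'(0)\big)dt+\lambda_k\,q_k'(0)_+ .$$
The last term is at most $1/Q$ by Theorem 3.1(ii). Hence every regular iteration satisfies
$$q_k(\lambda_k)-q_k(0)-\lambda_kq_k'(0)\ge\tfrac14 .\tag{A.4}$$

### Proof of Theorem 3.2

Fix a stage. The vectors $X$ and $P$ differ from
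$$\bar X=\Lambda(x,1)\qquad\text{and}\qquad\bar P=\sum_k\mu_kp_k$$
only by accumulated jitter, of norm at most $Q^{-3}$. Thus $X=t(y,1)$ with $|t-\Lambda|\le Q^{-3}$ and $\|y-x\|\le4Q^{-3}\le r$. The same reasoning applies to the trial points of a line search. So (3.2) holds at every query.

*Correctness of the tests.* If the primal test succeeds, then $U(\bar X)\le\Lambda/4$. By (3.2), $F(x)\le\ell+\Delta/4$.

If the dual test succeeds, then $V(\bar P)<T/4$, which forces $T>0$. Since every $p_k$ belongs to $\mathcal P$, a minimizer $x^\star$ satisfies
$$T(F^\star-\ell)/\Delta\ge\langle\bar P,(x^\star,1)\rangle\ge-V(\bar P)>-T/4 .$$
In either case, the new bounds are valid and $\Delta$ shrinks by the factor $3/4$.

*The weights are bounded.* We have $H(X_0,P_0)\le1/2$. A failed test gives $U\ge-1$ or $V\ge-1$, respectively, and $V\ge-1$ also holds initially. By Theorem 3.1(i), $U\le E+3/2$ after each primal move, and $V\le E+3/2$ after each dual move.

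The corresponding test therefore succeeds as soon as $\Lambda\ge5E$ or $T\ge5E$. Since $Q\ge5E$, a capped move passes its test.

*The weights grow.* Consider a regular iteration that starts at $X=t(y,1)$. Write $\lambda=\lambda_k$, $\gamma=\lambda/(t+\lambda)$ and $\Lambda'=\Lambda+\lambda$. By (3.2), the left side of (A.4) equals
$$\frac{t+\lambda}{\Delta}\Big(F(y+\gamma(s_k-y))-F(y)-\gamma F'(y;s_k-y)\Big).$$
Using (2.1) and $t+\lambda\ge\Lambda'/2$, we obtain
$$\frac\Delta4\le\frac{2C_f\lambda^2}{\Lambda'}+C_g\lambda .$$
One of the two terms on the right is at least $\Delta/8$. Hence
$$\Lambda'-\Lambda\ge\frac{\Delta}{8C_g}\qquad\text{or}\qquad\sqrt{\Lambda'}-\sqrt\Lambda\ge\frac{\lambda}{2\sqrt{\Lambda'}}\ge\frac18\sqrt{\frac\Delta{C_f}} .$$
Since $\Lambda\le5E$ in unsuccessful iterations, the number of regular iterations is at most
$$\frac{40EC_g}{\Delta}+8\sqrt{\frac{5EC_f}{\Delta}} .\tag{A.5}$$

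With the pair $(0,4G)$, this bounds the number of unsuccessful iterations by $\mathcal O(n\mathcal LG/\epsilon)<Q$. So the stage ends with a successful test. With the given pair $(C_f,C_g)$, its length is at most a constant times the sum of (A.5) and $\mathcal L$.

Suppose now that $C_g=0$. After $k$ unsuccessful iterations, Lemma A.1 and (T3) give $H=\mathcal O(k+\mathcal L)$, and hence $\Lambda=\mathcal O(k+\mathcal L)$. The same count yields
$$k=\mathcal O\Big(\sqrt{(k+\mathcal L)C_f/\Delta}+\mathcal L\Big),$$
that is, $k=\mathcal O(C_f/\Delta+\mathcal L)$.

*Summing over stages.* There are $\mathcal O(\mathcal L)$ stages, and their gaps $\Delta>\epsilon$ decrease geometrically. Summing the stage lengths gives both bounds. The total failure probability is $\mathcal O(\mathcal L/Q)\le\alpha$. ∎

### Proof of Theorem 3.3

Here $X$ and $P$ are within distance $Q^{-3}$ of $\bar X=\Lambda z(x)$ and $\bar P=\sum_k\mu_kp_k$. Every $p_k$ is a probability vector, because it is the slope of an affine minorant of $U$.

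*Correctness of the tests.* If the primal test succeeds, then
$$\Lambda\max_iz_i(x)\le U(\bar X)<\epsilon\Lambda/2 .$$
So $\Lambda>0$ and $x$ is an $\epsilon$-solution.

If the dual test succeeds, then $V(\bar P)<\epsilon T/2$. Since $\bar P\ge0$ and its entries sum to $T$, this says that $\sum_i\bar P_i\tau_i((As)_i-1)>0$ for every $s\in\mathcal X$. So (2.2) is infeasible.

*The weights are bounded.* We have $H(X_0,P_0)\le d\log d+1\le E$. As in the previous proof, $U\le2E+1$ after each primal move and $V\le2E+1$ after each dual move. A test therefore succeeds once its weight $\Lambda$ or $T$ reaches
$$\Gamma:=5E/\epsilon\le Q .$$
In particular, a capped move passes its test. In the rest of the proof, we consider only unsuccessful iterations, for which $\Lambda\le\Gamma$.

*Saturated rows.* Let $a^k=As_k\ge0$. The *load* of row $i$ is $Y_i=\sum_k\lambda_ka^k_i$, which is nondecreasing in time. Call a row *saturated* if $Y_i>2\Gamma$.

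A packing row satisfies $Y_i-(1+\epsilon/2)\Lambda=\bar X_i\le2E+2$, so it is never saturated.

Consider a covering row that is saturated at the start of move $k$. Its coordinate is at most $1-\Gamma$ on the segment $X+tS_k$, $0\le t\le\lambda_k$. The failed test gives $q_k(\lambda_k)\ge-2$. By Lemma A.1 and (T1), $q_k\ge-3\mathcal L-3\ge-E$ on this segment. Writing $p(t)=\nabla U(X+tS_k)$, we get
$$p_i(t)\le\exp\big((1-\Gamma+E)/d\big)\le e^{-3E/d}=Q^{-75}.$$
Thus the saturated rows contribute at most $d\rho^2Q^{-75}\le1$ to $\sum_ip_i(t)(a_i^k)^2$.

*One iteration.* Discard the at most $d$ iterations in which some row becomes saturated. Let $\mathcal J$ be the set of remaining regular iterations. For $k\in\mathcal J$, let $I_k$ be the set of unsaturated rows.

The second derivative $q_k''(t)$ is $1/d$ times the variance of the entries of $S_k$ under $p(t)$. Since $a^k\ge0$,
$$d\,q_k''(t)\le\sum_ip_i(t)(a_i^k-1)^2\le2+\sum_{i\in I_k}p_i(t)(a_i^k)^2 .$$
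Define
$$B_k=\lambda_k\Big(2+\sum_{i\in I_k}a_i^k\Big),\qquad M_k=\int_0^{\lambda_k}\big(1+\langle p(t),a^k\rangle\big)\,dt .$$
The left side of (A.4) is at most $\lambda_k\int_0^{\lambda_k}q_k''(t)\,dt\le B_kM_k/d$. Hence
$$B_kM_k\ge d/4\qquad\text{for }k\in\mathcal J.\tag{A.6}$$

*Summing $B_k$.* Rows in $I_k$ are still unsaturated after move $k$, so each row contributes at most $2\Gamma$ in total. Therefore
$$\sum_{k\in\mathcal J}B_k\le2\Gamma+2d\,\Gamma\le3d\,\Gamma .$$

*Summing $M_k$.* Here we sum over all unsuccessful iterations. Write $M_k=\lambda_k+M_k^++M_k^-$, where $M_k^+$ and $M_k^-$ collect the packing and covering rows.

If there are no packing rows, $M_k^+=0$. Otherwise, let
$$\Phi(Y)=d\log\sum_{i:\,\tau_i=1}e^{Y_i/d}.$$
The packing coordinates of $\bar X$ equal the loads up to a common shift, and the jitter changes each $p_i$ by a factor of at most $2$. So $p_i(t)\le2\,\partial_i\Phi(Y+ta^k)$ for every packing row, where $Y$ is the load before move $k$. Integrating and telescoping, we get
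$$\sum_kM_k^+\le2\big(\Phi(Y^{\rm end})-\Phi(0)\big)\le2\max_{i:\,\tau_i=1}Y_i^{\rm end}\le4\Gamma .$$

Next, integrating $q_k'(t)=\langle p(t),z(s_k)\rangle$ gives
$$M_k^-\le M_k^++\lambda_k+q_k(0)-q_k(\lambda_k).$$
The last two terms telescope, up to an error $\eta$ per iteration. The final value of $U$ is at least $-1$, so they sum to at most $U(0)+2\le\Gamma$. Thus $\sum_kM_k^-\le6\Gamma$ and $\sum_kM_k\le11\Gamma$.

*Conclusion.* By (A.6) and the Cauchy–Schwarz inequality,
$$|\mathcal J|\,\frac{\sqrt d}{2}\le\sum_{k\in\mathcal J}\sqrt{B_kM_k}\le\sqrt{3d\,\Gamma\cdot11\Gamma},$$
so $|\mathcal J|\le12\Gamma$. By (T2), the number of unsuccessful iterations is $\mathcal O(\Gamma+d+\mathcal L)=\mathcal O(d\mathcal L/\epsilon)$. This is less than $Q$, so a test succeeds. The failure probability is at most $2/Q\le\alpha$. ∎
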